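\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dx}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\title[Step-like NLS without integrability]{Long-time asymptotics for defocusing nonlinear Schr\"odinger equations with step-like data, without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

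\begin{abstract}
We consider the equation $iu_t+\Delta u=f(|u|^2)u$ with data that connect a plane wave to the vacuum or, more generally, two plane waves whose hydrodynamic Riemann problem has no shock. The nonlinearity may be any positive combination of positive powers, the domain may be the line or a periodic channel of dimension two or three, and the initial perturbation may have any finite energy. We show that the energy relative to the self-similar Euler flow stays bounded, and that the part of it lying in the rarefaction and vacuum sectors is integrable against $\dx t/t$. In a rarefaction sector we obtain an asymptotic formula for the solution, phase included, whose error tends to zero in mean square. In a vacuum sector the mass has a limiting velocity distribution. Asymptotics of this kind were previously known for the one-dimensional cubic equation, through inverse scattering.
\end{abstract}

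\maketitle

\section{Introduction}
\noindent
This paper concerns the long-time behavior of the defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
iu_t+\Delta u-f(|u|^2)u=0,\qquad u|_{t=0}=u_0,\qquad (x,y)\in\Omega\coloneqq\R\times Y,
\end{equation}
with the step-like boundary conditions
\begin{equation}\label{BC}
u\sim\alpha_\pm\e^{2i\beta_\pm x+i\omega_\pm t},\quad x\to\pm\infty,\qquad \omega_\pm\coloneqq-4\beta_\pm^2-f(\alpha_\pm^2),
\end{equation}
where $\alpha_->0$, $\alpha_+\ge0$, and $\beta_\pm\in\R$. The domain has dimension $d\le3$. The cross-section $Y$ is a point if $d=1$, and otherwise a product of $d-1$ circles of arbitrary lengths.

The model case is $\alpha_+=0$, $\alpha_-=\alpha$, $\beta_-=\beta$, in which a uniform gas is released into vacuum. For $d=1$ and $f(\rho)=2\rho$, Fromm, Lenells, and Quirchmayr \cite{FLQ} solved this problem by inverse scattering. In terms of $\xi=x/t$, they found a modulated plane wave for $\xi<4\beta-2\alpha$, decaying radiation for $\xi>4\beta+4\alpha$, no solitons, and in between
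\begin{equation}\label{FLQ}
u(x,t)=\frac{4\alpha+4\beta-\xi}{6}\,\e^{i(tS(\xi)+\Theta(\xi))}+O(t^{-1}).
\end{equation}
Here $S$ is a quadratic polynomial and $\Theta$ depends on the data. The amplitude and the fast phase in \eqref{FLQ} are those of a centered rarefaction wave of gas dynamics, which makes sense for other nonlinearities too. It is a working assumption of dispersive hydrodynamics that such waves emerge whether or not the equation is integrable \cite{EH,H}.

We prove this for large data. For example, let $f(\rho)=2\rho^\sigma$ with any $\sigma>0$, and put
\[
\xi_1=4\beta-2\sqrt\sigma\,\alpha^\sigma,\qquad \xi_2=4\beta+\frac{4\alpha^\sigma}{\sqrt\sigma},\qquad \zeta=\frac{\xi_2-\xi}{\xi_2-\xi_1}.
\]
Then for every $H^1$ perturbation of a smooth step on the line, the solution satisfies
\begin{equation}\label{power}
u=\alpha\zeta^{\frac1\sigma}\exp i\bigg\{\frac t4\Big(\xi^2-\frac{\sigma(\xi_2-\xi)^2}{2+\sigma}\Big)+\Theta(\xi)+\frac{\zeta^{\frac12-\frac1\sigma}}{2\alpha^2}\,h\big(\zeta^{\frac12+\frac1\sigma}t\big)\bigg\}+o(1)
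\end{equation}
in $L^2((\xi_1,\xi_2),\dx\xi)$ as $t\to\infty$. The data enter only through two real functions of one variable. The function $\Theta$ is the counterpart of the phase in \eqref{FLQ}. The function $h$ is a sound wave that enters the sector from the left; for data of this generality it is needed even in the cubic case.

We prove four theorems. They apply to all boundary conditions \eqref{BC} that produce no shock.
\begin{enumerate}[-]
\item Theorem \ref{thm1} gives a global solution. Its energy relative to the Euler flow is bounded for all time and is expelled, in an integrated sense, from the sectors in which the flow expands.
\item Theorem \ref{thm2}, the main result, is the general form of \eqref{power}.
\item Theorem \ref{thm3} gives uniform and pointwise convergence statements for $d=1$.
\item Theorem \ref{thm4} describes the vacuum sector.
\end{enumerate}

\subsection{Relation to earlier work}
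For the cubic equation on the line, the wave patterns produced by a step were classified by modulation theory in \cite{EGGK}. Rigorous asymptotics for pure steps with $\alpha_\pm>0$ are due to Jenkins \cite{J} in one case and to Wang and Yan \cite{WY} in all six. The case $\alpha_+=0$ was treated in \cite{FLQ} for regular perturbations with eight moments in $L^1$, and the transition regions between the sectors were later studied by Fan, Wang, and Zhang \cite{FWZ}. These proofs all rest on a Lax pair. The perturbation theory of Deift and Zhou \cite{DZ} goes beyond the integrable case, but concerns decaying data. For steps and general $f$ there are formal and numerical results, see \cite{EH,H}. We know of no earlier proof of long-time asymptotics for \eqref{NLS}--\eqref{BC} with $\alpha_-\ne\alpha_+$ in a non-integrable case. This includes the cubic (Gross--Pitaevskii) equation for $d=2,3$, where dark solitons and dispersive shocks are subject to transverse instabilities \cite{HI}.

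Theorem \ref{thm1} uses the relative entropy method of Dafermos \cite{Da} and DiPerna \cite{Di}. Its favorable sign at rarefaction waves is well known for the Euler equations, see \cite{CC,FK}. Its version for NLS and for capillary fluids, the modulated energy, has been used on bounded time intervals in, for instance, \cite{GLT,LZ}. To reach infinite times we must smooth the corners of the wave, as is done for viscous fluids \cite{MN}, but with no viscosity to absorb the errors. We do so by averaging the functional over translates of the exact wave on the scale $t^{1/3}$.

An energy bound determines the phase at best up to $O(\sqrt t)$, so Theorem \ref{thm2} needs further arguments. We pass to primitives of the conserved densities, a device from the theory of viscous shocks \cite{G}. They solve a linear hyperbolic system whose only nonlinear source is exactly the quantity dissipated in Theorem \ref{thm1}. We then show that one combination of the primitives follows the phase of $u$ along rays, up to an integrable error. This step does not require $u$ to be free of zeros or vortices.

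\subsection{What is not proved}
Our error terms are weaker than those of \cite{FLQ}, which are uniform and come with rates. In the sectors where the Euler flow is a constant state we prove only boundedness of the relative energy. For this reason we do not know whether $h$ has a limit for all localized data. Uniform convergence is obtained outside a small set of times. For $d\ge2$ we do not prove uniqueness of weak solutions. Dispersive shocks are not treated.

\subsection{Organization of the paper}
Section \ref{results} contains the statements. Sections \ref{sec1}--\ref{sec4} contain the proofs, one section for each theorem.

\subsection{Notation}
We give $Y$ total measure one and write $\av g=\int_Yg\,\dx y$ and $\|g\|=\|g\|_{L^2(Y)}$. We set $\rho=|u|^2$ and $j=\im(\bar uu_x)$, with initial values $\rho_0$ and $j_0$. For a function $G$ of the density,
\[
G(\rho|\varrho)\coloneqq G(\rho)-G(\varrho)-G'(\varrho)(\rho-\varrho).
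\]
Functions of $\xi$ are also viewed as functions of $(x,t)$ through $\xi=x/t$. We fix an even function $\eta\in C_c^\infty(-1,1)$ with $\eta\ge0$ and $\int\eta=1$, and put $\eta_L=L^{-1}\eta(\cdot/L)$. Convolutions are in $x$ unless stated otherwise. Throughout, $\ell=(1+t)^{1/3}$. Constants $C$ may depend on the data but not on $t$, and $\asymp$ denotes two-sided bounds.

\section{Main results}\label{results}

\subsection{The nonlinearity and the Euler flow}
We assume that $f\in C[0,\infty)\cap C^\infty(0,\infty)$, that $f(0)=0$ and $f'>0$, and that $\gamma(\rho)\coloneqq1+\rho f''(\rho)/f'(\rho)$ satisfies
\begin{equation}\label{Hf}
0<\gamma_1\le\gamma\le\gamma_2<\infty,\qquad \gamma\text{ has bounded variation on }(0,1].
\end{equation}
This holds for every finite sum $f=\sum a_k\rho^{\sigma_k}$ with $a_k,\sigma_k>0$, since $\gamma$ is then nondecreasing and lies between $\min\sigma_k$ and $\max\sigma_k$. Put
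\[
F(\rho)=\int_0^\rho f,\qquad P=\rho f-F,\qquad c(\rho)=\sqrt{2\rho f'(\rho)},\qquad \Lambda(\rho)=\int_0^\rho\frac{c(s)}{2s}\,\dx s .
\]
The dispersionless limit of \eqref{NLS} is the Euler system
\begin{equation}\label{Euler}
R_t+2(RV)_x=0,\qquad (RV)_t+\big(2RV^2+P(R)\big)_x=0,
\end{equation}
with characteristic speeds $\lambda_1=2V-c(R)$ and $\lambda_2=2V+c(R)$. The conditions \eqref{BC} correspond to the states $R_\pm=\alpha_\pm^2$, $V_\pm=2\beta_\pm$. We assume that they produce no shock, that is,
\begin{equation}\label{noshock}
V_+-V_-\ge|\Lambda(R_+)-\Lambda(R_-)|.
\end{equation}
If $\alpha_+=0$, then \eqref{noshock} is no restriction: $\beta_+$ does not enter the problem and may be taken as large as we like.

Let $k_\pm=V_\pm\mp\Lambda(R_\pm)$, and define $R_*\le\min(R_-,R_+)$ by $2\Lambda(R_*)=\max(k_--k_+,0)$. The self-similar solution $(R,V)(\xi)$ of the Riemann problem is the following continuous function, with break points $\xi_1\le\xi_2\le\xi_3\le\xi_4$.
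\begin{itemize}
\item It equals $(R_-,V_-)$ for $\xi\le\xi_1$ and $(R_+,V_+)$ for $\xi\ge\xi_4$.
\item On $[\xi_1,\xi_2]$, $R$ decreases from $R_-$ to $R_*$, with $V=k_--\Lambda(R)$ and $\lambda_1=\xi$.
\item On $[\xi_3,\xi_4]$, $R$ increases from $R_*$ to $R_+$, with $V=k_++\Lambda(R)$ and $\lambda_2=\xi$.
\item On $[\xi_2,\xi_3]$ it is constant if $R_*>0$, and equals $(0,\xi/2)$ if $R_*=0$.
\end{itemize}
The flow expands on the open set
\[
\X\coloneqq(\xi_1,\xi_2)\cup(\xi_3,\xi_4)\quad\text{if }R_*>0,\qquad \X\coloneqq(\xi_1,\xi_4)\quad\text{if }R_*=0 .
\]
From now on $c=c(R(\xi))$ and $c_-=c(R_-)$. We also put
\[
\mu=f(R),\qquad S=\xi V-V^2-\mu,\qquad b=\sqrt{\frac{Rc}{R_-c_-}} .
\]

\subsection{Solution of the Cauchy problem}
Fix a smooth function $U(x,t)$ that equals the plane waves \eqref{BC} for $\pm x\ge1$. Our only assumption on the data is
\begin{equation}\label{Hu}
u_0-U(\cdot,0)\in H^1(\Omega)\cap L^{2\gamma_2+2}(\Omega).
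\end{equation}
This space is $H^1(\Omega)$ unless $d=3$ and $\gamma_2>2$. Let $\Pi_N$ be the projection onto the Fourier modes on $Y$ whose indices are all at most $N$ in absolute value, and let $\Pi_\infty$ be the identity.

\begin{definition*}
For $N\le\infty$, an \emph{$N$-solution} is a solution $u=\Pi_Nu$ of
\begin{equation}\label{Gal}
iu_t+\Delta u=\Pi_N\big(f(|u|^2)u\big),\qquad u|_{t=0}=\Pi_Nu_0,
\end{equation}
which is bounded on compact time intervals and for which $u-U$ is continuous with values in $H^1(\Omega)$. A \emph{strong solution} is an $\infty$-solution on $[0,\infty)$. A \emph{global solution} is either a strong solution or a limit, in $C([0,T];L^2_{\rm loc})$ for all $T$, of $N$-solutions along a sequence $N\to\infty$.
\end{definition*}

For $d=1$ these notions coincide. The relative energy is
\[
\E(t)\coloneqq\int_\Omega\big(e+|\nabla_yu|^2\big),\qquad e\coloneqq|u_x-iVu|^2+F(\rho|R).
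\]
Conditions \eqref{Hf}, \eqref{noshock}, and \eqref{Hu} are assumed in all four theorems.

\begin{theorem}[Existence and stability]\label{thm1}
There is a global solution. If $d=1$, it is unique and strong. Every global solution solves \eqref{NLS} in the sense of distributions and satisfies
\begin{equation}\label{main1}
\sup_{t>0}\E(t)+\int_1^\infty\!\!\int_{t\X}\av e\,\dx x\,\frac{\dx t}t<\infty .
\end{equation}
\end{theorem}
\begin{proof}See Section \ref{sec1}.\end{proof}

\begin{remark*}
In the left sector $x<\xi_1t$, the theorem bounds $|u|-\alpha_-$ and $\nabla(\e^{-2i\beta_-x}u)$ in $L^2$, uniformly in time. This matches the size of the $t^{-1/2}$ correction in \cite[Theorem 2.4]{FLQ}. The second term in \eqref{main1} shows that no soliton, vortex, or other structure with $\int e$ bounded below can remain in $t\X$.
\end{remark*}

\subsection{Asymptotics in a rarefaction sector}
We state the result for $(\xi_1,\xi_2)$. The sector $(\xi_3,\xi_4)$ reduces to this one under $x\mapsto-x$. Define
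\[
h_0(t)\coloneqq\int_{-2c_-t}^0\Big\langle\frac{\xi_1}2(\rho_0-R_-)-(j_0-R_-V_-)\Big\rangle\,\dx x .
\]

\begin{theorem}[Asymptotics in a rarefaction sector]\label{thm2}
Suppose $\xi_1<\xi_2$ and let $u$ be a global solution. There are a measurable function $\Theta\colon(\xi_1,\xi_2)\to\R$ and a continuous function $h\colon[0,\infty)\to\R$ with the following properties.
\begin{enumerate}[\upshape(a)]
\item As $t\to\infty$, in $L^2((\xi_1,\xi_2)\times Y)$,
\begin{equation}\label{main2}
u(\xi t,y,t)=\sqrt{R(\xi)}\,\exp i\Big\{tS(\xi)+\Theta(\xi)+\frac{b(\xi)}{2R(\xi)}\,h\big(b(\xi)t\big)\Big\}+o(1).
\end{equation}
\item The quantity $\limsup_{T\to\infty}\frac1T\int_0^T|h-h_0|\,\dx t$ is finite. For a strong solution it is at most $\frac{\max(2,\gamma_2)}{2c_-}\limsup_{t\to\infty}\E(t)$.
\item If $\alpha_+=0$, there is a function $\mathcal M$ such that, in $L^1_{\rm loc}([\xi_1,\xi_2))$,
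\begin{equation}\label{mass}
\int_{\xi t}^\infty\av\rho\,\dx x=t\int_\xi^{\xi_2}R+\mathcal M(\xi)-\frac bc\,h(bt)+o(1).
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}See Section \ref{sec2}.\end{proof}

\begin{remark*}[Localized data]
For $f=2\rho^\sigma$ and $\alpha_+=0$ one has $c=c_-\zeta$ and $R=\alpha^2\zeta^{2/\sigma}$, so \eqref{main2} becomes \eqref{power}. If $\sigma=1$, then $S$ is the function $2g_\infty$ of \cite{FLQ}. For any $f$, if $u_0-U(\cdot,0)$ is also integrable, an integration by parts shows that $h_0$ has a finite limit. Then $h$ is bounded in the mean, and by \eqref{mass} the Euler flow predicts the mass beyond a ray with an error that is $O(1)$ in $L^1_{\rm loc}$.
\end{remark*}

\begin{remark*}[The term with $h$ cannot be omitted]
Let $d=1$, $f=2\rho$, $\alpha_+=0$, and $u_0=(\alpha+|x|^{-2/3})\e^{2i\beta x}$ for $x\le-1$. Then $|h_0(t)|\asymp t^{1/3}$ for large $t$, so $|h|\to\infty$ in density by (b). Let $g=b/(2R)$, and suppose that $\e^{igh(bt)}$ had a limit $Z$ in $L^1(I)$ on a compact interval $I\subset(\xi_1,\xi_2)$. Then $|Z|=1$, and Fubini's theorem gives
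\[
\frac1T\int_T^{2T}\!\!\int_I|\e^{ig(\xi)h(\tau)}-Z(\xi)|\,\dx\xi\,\dx\tau\to0 .
\]
Since $g'\ne0$, this contradicts the Riemann--Lebesgue lemma. Thus no formula of the form \eqref{FLQ} holds for this datum, even with error $o(1)$.
\end{remark*}

\subsection{Pointwise asymptotics}

\begin{theorem}[Pointwise asymptotics]\label{thm3}
Let $d=1$.
\begin{enumerate}[\upshape(a)]
\item There is a set $\mathcal T\subset[1,\infty)$ with $\int_{\mathcal T}\dx t/t<\infty$ such that
\[
\sup_{\xi\in\X}\big||u(\xi t,t)|^2-R(\xi)\big|\to0\qquad\text{as }t\to\infty,\ t\notin\mathcal T .
\]
\item For almost every $\xi\in\X$, as $t\to\infty$ without restriction, $|u(\xi t,t)|^2\to R(\xi)$ and
\[
u(\xi t+x,t)-\e^{iV(\xi)x}u(\xi t,t)\to0\qquad\text{locally uniformly in }x .
\]
\end{enumerate}
\end{theorem}
\begin{proof}See Section \ref{sec3}.\end{proof}

\subsection{Asymptotics in the vacuum sector}
Suppose $R_*=0$. Put $I_0=(\xi_2,\xi_3)$ if $\alpha_+>0$, and $I_0=(\xi_2,\infty)$ if $\alpha_+=0$.

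\begin{theorem}[Asymptotics in the vacuum sector]\label{thm4}
For every global solution there is a Radon measure $\nu$ on $I_0$ such that
\[
\lim_{t\to\infty}\int_\R\varphi(x/t)\av\rho\,\dx x=\int\varphi\,\dx\nu,\qquad\varphi\in C_c(I_0).
\]
If $\alpha_+=0$, then $\int(\xi-\xi_2)^2\,\dx\nu<\infty$.
\end{theorem}
\begin{proof}See Section \ref{sec4}.\end{proof}

This is a weak form of the $t^{-1/2}$ asymptotics of \cite[Theorem 2.5]{FLQ}, where the density of $\nu$ is expressed through the reflection coefficient.

\section{Proof of Theorem \ref{thm1}}\label{sec1}

\subsection{Preliminaries}

\begin{lemma}\label{lemF}
The following estimates hold.
\begin{enumerate}[\upshape(a)]
\item $\rho f'\asymp f$, $\rho f\asymp F\asymp P$, and $\gamma_1F(\rho|\varrho)\le P(\rho|\varrho)\le\gamma_2F(\rho|\varrho)$.
\item $F(\rho|\varrho)\asymp\big(\sqrt{F(\rho)}-\sqrt{F(\varrho)}\big)^2$ for all $\rho,\varrho\ge0$.
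\item For $\varrho$ in a compact subset of $(0,\infty)$, we have $F(\rho|\varrho)\asymp(\rho-\varrho)^2$ if $\rho\le2\varrho$, and $F(\rho|\varrho)\asymp\rho f(\rho)$ if $\rho\ge2\varrho$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $P'=\rho f'$ and $P''=\gamma F''=\gamma P'/\rho$. Hence $P'(0+)=0$, and (a) follows by integration. Also, $f'$, $f$, and $F$ change by bounded factors when the argument is doubled, and $(\sqrt F)'\asymp\sqrt{f'}$. So both sides of (b) are comparable to $f'(\varrho)(\rho-\varrho)^2$ if $\frac12\le\rho/\varrho\le2$. Both sides increase when the smaller of $\rho,\varrho$ decreases. In the remaining range they are therefore comparable to $F(\max(\rho,\varrho))$. This proves (b) and (c).
\end{proof}

Differentiating the relations that define the flow gives $V'=1/(2+\gamma(R))$ in the rarefaction sectors. Thus $V'\ge1/(2+\gamma_2)$ a.e.\ on $\X$, $V'=0$ a.e.\ outside $\X$, and $V'$ has bounded variation. Moreover,
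\begin{equation}\label{profile}
\mu'=(\xi-2V)V'\quad\text{on }\R,\qquad (\xi-2V)^2=c^2=2P'(R)\quad\text{on }\X .
\end{equation}
In particular $S'=V$. The functions $V$, $\mu$, and $c$ are Lipschitz. So is $\sqrt{F(R)}$, because $\sqrt{f'(R)}\,|R'|=\sqrt{2R}\,V'$ in the rarefaction sectors.

Put $A=V^2-\mu$ and $B=P(R)$, so that
\begin{equation}\label{linear}
e=|u_x|^2+F(\rho)-2Vj+A\rho+B .
\end{equation}
Since $A'=(4V-\xi)V'$ and $B'=R(\xi-2V)V'$, the second derivatives $V_{xx}$, $A_{xx}$, $B_{xx}$ are measures on $\R$ of total variation $O(1/t)$.

For functions $\mathsf V,\mathsf A,\mathsf B,\mathsf C$ of $(x,t)$, let
\[
\mathcal I[\mathsf V,\mathsf A,\mathsf B,\mathsf C]\coloneqq-2\mathsf V_x\big(2|u_x|^2+P(\rho)\big)+2(\mathsf A_x-\mathsf V_t)j+\mathsf A_t\rho+\mathsf B_t+\mathsf C_x .
\]
By \eqref{profile},
\[
A_x-V_t=4VV_x,\qquad A_t=\big(2P'(R)-4V^2\big)V_x,\qquad B_t+2(VB)_x=2\big(P(R)-RP'(R)\big)V_x .
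\]
Therefore
\begin{equation}\label{sign}
\mathcal I[V,A,B,2VB]=-2V_xQ,\qquad Q\coloneqq2|u_x-iVu|^2+P(\rho|R)\asymp e .
\end{equation}

\subsection{Balance laws}
For $w=u-U$, equation \eqref{Gal} reads $iw_t+\Delta w=G(w)$, where $G(w)=\Pi_N(f(|u|^2)u)-iU_t-U_{xx}$. The map $u\mapsto f(|u|^2)u$ is $C^1$ on $\C$ and smooth away from $0$. On each half-line $\pm x\ge1$, $U$ is either zero or an exact solution of constant nonzero modulus. Hence, for bounded times and $w,w'$ in a bounded subset of $L^\infty$,
\begin{equation}\label{G}
\|G(w)\|_{H^1}\le C(1+\|w\|_{H^1}),\qquad\|G(w)-G(w')\|_{L^2}\le C\|w-w'\|_{L^2}.
\end{equation}
So $N$-solutions are unique. If $N<\infty$, then $\Pi_NH^1\subset L^\infty$. The contraction principle in a ball of $L^\infty_tH^1$ with the metric of $L_t^\infty L^2$, as in \cite{K}, then gives a local $N$-solution. By \eqref{G} it continues as long as $u$ stays bounded.

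\begin{lemma}\label{lemlaws}
Every $N$-solution, $N\le\infty$, satisfies
\begin{equation}\label{laws}
\av\rho_t+2\av j_x=0,\qquad\av j_t+\big\langle2|u_x|^2+P(\rho)-\tfrac12\rho_{xx}\big\rangle_x=0 .
\end{equation}
Suppose that $\mathsf V,\mathsf A,\mathsf B,\mathsf C$ are smooth and, locally uniformly in $t$, equal the limits of $V,A,B,2VB$ at $\pm\infty$ for large $\pm x$. Then
\begin{equation}\label{energy}
\frac{\dx}{\dx t}\int_\Omega\big(|\nabla u|^2+F(\rho)-2\mathsf Vj+\mathsf A\rho+\mathsf B\big)=\int_\Omega\big(\mathcal I[\mathsf V,\mathsf A,\mathsf B,\mathsf C]+\mathsf V_{xxx}\rho\big).
\end{equation}
\end{lemma}
\begin{proof}
For smooth solutions, these follow from the local conservation of mass, momentum, and energy. The projection drops out on integration over $Y$, since $u$, $u_x$, and $u_t$ lie in its range. The energy flux is $-2\re(\bar u_tu_x)$. The flux of the integrand in \eqref{energy} at $x=\pm\infty$ is thus
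\[
2(V^2+\mu)VR-2V\big(2V^2R+P(R)\big)+2(V^2-\mu)VR=-2VB,
\]
which accounts for the term $\mathsf C_x$.

In general, let $w_n=\phi_n*w$, where $\phi_n$ are mollifiers on $\Omega$. Then $u_n=U+w_n$ solves the equation with the extra force $\phi_n*G(w)-G(w_n)$. By \eqref{G}, this force tends to zero strongly in $L^2$ and weakly in $H^1$, boundedly in $t$. This gives \eqref{laws}. In \eqref{energy} the force is paired with
\[
-\Delta u_n+f(|u_n|^2)u_n+2i\mathsf V\partial_xu_n+(i\mathsf V_x+\mathsf A)u_n .
\]
This expression vanishes on the plane waves for large $|x|$, and it converges strongly in $H^{-1}(\Omega)$. So the pairing tends to zero.
\end{proof}

\subsection{The energy estimate}
We prove \eqref{main1} for $N$-solutions, on their interval of existence and uniformly in $N\le\infty$. Let $e_a$ and $Q_a$ be $e$ and $Q$ with the flow evaluated at $(x-a)/t$. For $t\ge1$ put
\[
\bar e=\int\eta_\ell(a)e_a\,\dx a,\qquad\bar\E=\int_\Omega\big(\bar e+|\nabla_yu|^2\big).
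\]
By \eqref{linear}, $\bar\E$ is the functional in \eqref{energy} with $(\mathsf V,\mathsf A,\mathsf B,\mathsf C)=\eta_\ell*(V,A,B,2VB)$. For $0\le t\le1$ we define $\bar e$ and $\bar\E$ by freezing these multipliers at their values for $t=1$. Lemma \ref{lemF}(b) gives
\begin{equation}\label{coercive}
\rho+|j|+|u_x|^2+F(\rho)\le C(1+e_a),
\end{equation}
and hence the same bound with $\bar e$ in place of $e_a$.

The projections $\Pi_N$ are uniformly bounded on $H^1\cap L^{2\gamma_2+2}$, and $F(\rho)\le C\rho^{1+\gamma_2}$ for $\rho\ge1$. So $\bar\E(0)\le C$ by \eqref{Hu}. On $[0,1]$, \eqref{energy} and \eqref{coercive} give $\bar\E'\le C(1+\bar\E)$.

For $t\ge1$ we use \eqref{sign} and the linearity of $\mathcal I$ in the multipliers:
\[
\bar\E'+\frac2t\int_\Omega\!\int\eta_\ell(a)V'\Big(\frac{x-a}t\Big)Q_a\,\dx a
=\int_\Omega\Big(\mathsf V_{xxx}\rho+\dot\ell\,\big(\rho\,\partial_\ell\mathsf A-2j\,\partial_\ell\mathsf V+\partial_\ell\mathsf B\big)\Big).
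\]
Since $\eta$ is even, $\kappa(x)\coloneqq\int_x^\infty s\eta(s)\,\dx s$ has compact support, and $\partial_\ell\eta_\ell=\ell\,\partial_x^2\kappa_\ell$ with $\kappa_\ell=\ell^{-1}\kappa(\cdot/\ell)$. The coefficients on the right are therefore $\eta_\ell'*V_{xx}$ and $\dot\ell\ell\,\kappa_\ell*g_{xx}$ with $g=V,A,B$. Each is $O(t^{-4/3})$ in $L^1\cap L^\infty(\R)$. By \eqref{coercive}, the right-hand side is at most $Ct^{-4/3}(1+\bar\E)$. Gronwall's inequality yields
\begin{equation}\label{averaged}
\sup_{t\ge0}\bar\E+\int_1^\infty\!\!\int_\Omega\!\int\eta_\ell(a)V'\Big(\frac{x-a}t\Big)e_a\,\dx a\,\frac{\dx t}t\le C .
\end{equation}

It remains to remove the average. Let $t\ge1$ and $|a|\le\ell$. Lemma \ref{lemF}(b), \eqref{coercive}, and the Lipschitz bounds for $V$ and $\sqrt{F(R)}$ give
\[
e\le Ce_a+C(\ell/t)^2\,\mathbf 1_{\{|x|\le Ct\}} .
\]
The last term has integral $O(t^{-1/3})$. If $t$ is large and $x\in t\X$, then one of the intervals $[x-\ell,x]$ and $[x,x+\ell]$ lies in $t\X$, so that $\int\eta_\ell(a)V'((x-a)/t)\,\dx a\ge1/(4+2\gamma_2)$. Finally, $e\le C(\bar e+\mathbf 1_{\{|x|\le C\}})$ for $t\le1$. Thus \eqref{averaged} implies \eqref{main1}.

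For $N<\infty$, \eqref{main1} and \eqref{coercive} bound $u$ in $L^\infty$, so the $N$-solution exists for all time. This proves the theorem for $d=1$, and proves \eqref{main1} for strong solutions.

\subsection{The limit $N\to\infty$}
On bounded subsets of $\Omega$, and uniformly in $t$, the $N$-solutions $u_N$ are bounded in $H^1$ and $F(|u_N|^2)$ is bounded in $L^1$. Since $f(\rho)\sqrt\rho\asymp F(\rho)/\sqrt\rho$, the functions $f(|u_N|^2)u_N$ are locally equi-integrable, and $\partial_tu_N$ is locally bounded in $H^{-2}$. A subsequence therefore converges in $C([0,T];L^2_{\rm loc})$ for all $T$. Any limit solves \eqref{NLS}, and satisfies \eqref{main1} by lower semicontinuity. This completes the proof of Theorem \ref{thm1}.\hfill$\square$

\medskip
We record the balance laws in the form needed below. Let
\[
m\coloneqq\av\rho-R,\qquad p\coloneqq\av j-RV .
\]
These are continuous in $t\ge0$ as distributions in $x$, with $(R,V)$ at $t=0$ understood as the step.

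\begin{proposition}\label{propq}
For every global solution there is a measurable family of nonnegative measures $q(t)$ on $\R$, $t>0$, such that $\av e\,\dx x\le Cq(t)$ and $q(t)(\R)\le C$ for a.e.\ $t$,
\begin{equation}\label{qint}
\int_1^\infty q(t)(t\X)\,\frac{\dx t}t<\infty,
\end{equation}
and
\begin{equation}\label{system}
m_t+2p_x=0,\qquad p_t+\Big((\lambda_1+\lambda_2)p-\tfrac12\lambda_1\lambda_2m+q-\tfrac12\av\rho_{xx}\Big)_x=0 .
\end{equation}
For a strong solution, $q=\av Q\,\dx x$.
\end{proposition}
\begin{proof}
For $N$-solutions, subtract \eqref{Euler} from \eqref{laws} and use
\[
\av{2|u_x|^2+P(\rho)}-2RV^2-P(R)=\av Q+4Vp+\big(P'(R)-2V^2\big)m .
\]
For a limit of $N$-solutions, $m$ and $p$ converge weakly in $L^1_{\rm loc}$, and we let $q(t)\,\dx t$ be a weak-$*$ limit point of $\av{Q}\,\dx x\,\dx t$. The bounds persist by lower semicontinuity, because $\X$ is open.
\end{proof}

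\section{Proof of Theorem \ref{thm2}}\label{sec2}
\noindent
Let $\D_k=\partial_t+\lambda_k\partial_x$. In the sector $\xi_1<\xi<\xi_2$, the operator $\D_1$ is the time derivative along rays and annihilates functions of $\xi$. Wherever $R$ is bounded below, Lemma \ref{lemF}(c) gives
\begin{equation}\label{dev}
(|u|-\sqrt R)^2\le Ce,\qquad|\rho-R|+|j-RV|+|(f(\rho)-\mu)u|\le C(\sqrt e+e).
\end{equation}

\subsection{The primitives}
By \eqref{system} there are functions $M$ and $J$ on $\R\times[0,\infty)$, vanishing at the origin, such that $M_x=m$, $J_x=p$, and
\begin{equation}\label{MJ}
M_t+2J_x=0,\qquad J_t+(\lambda_1+\lambda_2)J_x-\tfrac12\lambda_1\lambda_2M_x=-q+\tfrac12\av\rho_{xx}.
\end{equation}
Their mollifications in $x$ are locally Lipschitz in $(x,t)$. Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$. We use the one-sided mollification
\[
\tilde g(x,t)\coloneqq\int\chi(a)\,g(x+\ell a,t)\,\dx a,
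\]
extended to measures in the usual way. Define
\[
W_1\coloneqq\tilde J-\tfrac12\lambda_2\tilde M,\qquad W_2\coloneqq\tilde J-\tfrac12\lambda_1\tilde M,\qquad h(t)\coloneqq W_2(\xi_1t,t).
\]

\begin{proposition}\label{propW}
Part {\upshape(b)} of Theorem \ref{thm2} holds. Moreover, there are functions $W_1^\infty$ and $W_2^\infty$ such that, in $L^1_{\rm loc}([\xi_1,\xi_2))$,
\begin{equation}\label{Wlim}
W_1(\xi t,t)=W_1^\infty(\xi)+o(1),\qquad W_2(\xi t,t)=W_2^\infty(\xi)+b\,h(bt)+o(1).
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: transport equations.} Fix $\xi_*\in(\xi_1,\xi_2)$. By \eqref{dev}, \eqref{coercive}, and the bound on $\E$,
\begin{equation}\label{L1}
\int_{-X\le x\le\xi_*t+\ell}(|m|+|p|)\,\dx x\le C\sqrt X\qquad\text{for }X\ge1+t .
\end{equation}
We write $r$ for any function satisfying
\begin{equation}\label{rem}
\int_{-X\le x\le\xi_*t}|r|\,\dx x\le C(1+t)^{-2/3}\sqrt X\qquad\text{for }X\ge1+t .
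\end{equation}
Then \eqref{MJ} gives
\[
\tilde M_t+2\tilde J_x=r,\qquad\tilde J_t+(\lambda_1+\lambda_2)\tilde J_x-\tfrac12\lambda_1\lambda_2\tilde M_x=-\tilde q+r .
\]
Indeed, three of the errors are averages of $|m|+|p|$ over $[x,x+\ell]$ times a factor $O((1+t)^{-2/3})$. The factor is $\dot\ell$ for the time dependence of the mollifier, $\min(1,\ell/t)$ for the commutator with the coefficients, and $\ell^{-2}$ for $\tilde m_{xx}$. The remaining error $\frac12\tilde R_{xx}$ has $L^1$ norm $O(1/\ell)$, since $R$ has bounded variation.

For $\xi<\xi_*$ we have $\D_1\lambda_2=0$ and $\D_2\lambda_1=(2c/t)\mathbf 1_{\{\xi>\xi_1\}}$. Also $c\tilde M=W_2-W_1$. Hence
\begin{equation}\label{transport}
\D_1W_1=-\tilde q+r,\qquad\D_2W_2+\frac{W_2-W_1}t\,\mathbf 1_{\{\xi>\xi_1\}}=-\tilde q+r .
\end{equation}

\emph{Step 2: the rarefaction sector.} Here $cR'/R=-2V'$ and $2V'-c'=1$, so $b'/b=-1/(2c)$. In the variables $s=\log t$ and $\theta=-\log b(\xi)\in[0,\theta_*]$, where $\theta_*=-\log b(\xi_*)$, the system \eqref{transport} becomes
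\[
\partial_sW_1=g_1,\qquad(\partial_s+\partial_\theta+1)W_2=W_1+g_2,\qquad g_k=t(-\tilde q+r).
\]
Because $\chi$ is supported in $(0,1)$, we have $\int_{\xi_1t}^{\xi_*t}\tilde q\,\dx x\le q(t)(t\X)$ for large $t$. By \eqref{qint} and \eqref{rem},
\[
\int^\infty\!\!\int_0^{\theta_*}|g_k|\,\dx\theta\,\dx s\le C\int^\infty\big(q(t)(t\X)+t^{-1/6}\big)\frac{\dx t}t<\infty .
\]
Thus $W_1$ has a limit $W_1^\infty$ in $L^1(0,\theta_*)$. Integrating the second equation from $\theta=0$ gives, for a.e.\ $\theta$,
\[
W_2(\theta,s)=\e^{-\theta}h(\e^{s-\theta})+\int_0^\theta\e^{\theta'-\theta}(W_1+g_2)(\theta',s-\theta+\theta')\,\dx\theta' .
\]
The integral differs from $W_2^\infty(\theta)\coloneqq\int_0^\theta\e^{\theta'-\theta}W_1^\infty\,\dx\theta'$ by a function whose $L^1(0,\theta_*)$ norm is at most
\[
\int_{s-\theta_*}^s\big(\|W_1(\cdot,s')-W_1^\infty\|_{L^1}+\|g_2(\cdot,s')\|_{L^1}\big)\,\dx s' .
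\]
This tends to zero, which proves \eqref{Wlim}.

\emph{Step 3: the left sector.} The characteristic of $\D_2$ that reaches $(\xi_1t,t)$ from the left is $x=\xi_1\tau-2c_-(t-\tau)$, $0\le\tau\le t$. By \eqref{transport}, for a.e.\ $t$,
\[
h(t)=W_2(-2c_-t,0)+\int_0^t(-\tilde q+r)\big(\xi_1\tau-2c_-(t-\tau),\tau\big)\,\dx\tau .
\]
By definition, $h_0(t)=(J-\frac12\xi_1M)(-2c_-t,0)$. So \eqref{L1} gives $\int_0^T|W_2(-2c_-t,0)-h_0(t)|\,\dx t\le C\sqrt T$ for $T\ge1$. Changing the order of integration and using \eqref{rem} with $X=CT$, we find
\[
\int_0^T|h-h_0|\,\dx t\le\frac1{2c_-}\int_0^Tq(\tau)(\R)\,\dx\tau+CT^{5/6}.
\]
This proves (b), since $Q\le\max(2,\gamma_2)e$.
\end{proof}

By \eqref{L1}, mollifying $M$ or $J$ on any scale at most $\ell$ changes it by $O(\ell\sqrt t/t)=O(t^{-1/6})$ in $L^1_{\rm loc}([\xi_1,\xi_2),\dx\xi)$. If $\alpha_+=0$, applying \eqref{main1} with two different values of $V_+$ shows that $u$ and $u_x$ are square integrable on $x>0$, locally uniformly in $t$. Then $M+\int_x^\infty m$ is constant. Part (c) now follows from \eqref{Wlim} and $\tilde M=(W_2-W_1)/c$.

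\subsection{Local averages}
Fix a compact interval $I\subset(\xi_1,\xi_2)$ and let $R_0=\min_IR$. In the rest of this section $x\in tI$ and $t$ is large. There the flow is a smooth function of $\xi$. The function $v\coloneqq u\,\e^{-itS}$ satisfies $|v_x|=|u_x-iVu|$ and
\begin{equation}\label{veq}
v_t+2Vv_x+V_xv=i\Delta v-i\mathcal N,\qquad\mathcal N\coloneqq(f(\rho)-\mu)v .
\end{equation}
For a fixed length $L$ we write $g_L=\eta_L*g$, and we split
\[
v_L=w+z,\qquad w(x,t)\coloneqq\av{v_L}.
\]
If $d=1$, then $z=0$ and we take $L=1$. If $d\ge2$, then $\|\nabla_yz\|^2\le\|\eta\|_\infty L^{-1}\sup\E$. Since $\dim Y\le2$, the inequalities of Poincar\'e and Ladyzhenskaya allow us to fix $L$ so large that
\begin{equation}\label{zsmall}
\|z\|\le\tfrac14\sqrt{R_0},\qquad\|z\|_{L^4(Y)}^2\le\tfrac14\sqrt{R_0}\,\|z\| .
\end{equation}
From now on constants may depend on $I$ and $L$.

We call a function $g(x,t)\ge0$ \emph{negligible} if $\int^\infty\!\int_Ig(\xi t,t)\,\dx\xi\,\dx t<\infty$. By Proposition \ref{propq},
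\[
\eps(x,t)\coloneqq q(t)([x-L,x+L])+t^{-2}
\]
is bounded and negligible, and $\int_{x-L}^{x+L}\av e\le C\eps$. Together with \eqref{dev}, this gives, for $|x'-x|\le L$,
\begin{equation}\label{local}
\begin{aligned}
\|v(x')-v_L(x)\|+\|\partial_xv_L\|+\|\partial_x^2v_L\|+\big\||v_L|-\sqrt R\big\|&\le C\sqrt\eps,\\
(|m|+|p|+\av{|\mathcal N|})_L&\le C\sqrt\eps .
\end{aligned}
\end{equation}

The dissipation in \eqref{main1} does not contain $\nabla_yu$. The next lemma makes up for this by a virial identity in the transverse variables.

\begin{lemma}\label{lemz}
The function $\|z\|^2$ is negligible.
\end{lemma}
\begin{proof}
Let $K=(-\Delta_y)^{-1}$ on functions of mean zero, so that $\|Kz\|_{L^\infty(Y)}\le C\|z\|$. By \eqref{veq} and \eqref{local},
\[
\|i\partial_tv_L+\Delta_yv_L\|_{L^1(Y)}\le C\sqrt\eps .
\]
In particular $\D_1w=O(\sqrt\eps)$. Since $z$ is bounded in $H^1(Y)$ and $z_t$ in $H^{-2}(Y)$, the function $\av{zKz}$ is Lipschitz, and
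\[
i\D_1\av{zKz}=2\av{z^2}+O(\sqrt\eps\,\|z\|).
\]
The bounded function $H\coloneqq\re(i\bar w^2\av{zKz})$ therefore satisfies
\begin{equation}\label{virial}
\D_1H=4\|\re(\bar wz)\|^2-2|w|^2\|z\|^2+O(\sqrt\eps\,\|z\|).
\end{equation}

Suppose first that $\eps\le\eps_0$, a small constant. Then $|w|\ge\frac12\sqrt{R_0}$ by \eqref{zsmall} and \eqref{local}. We use the elementary inequality
\[
0\le|w|\,|w+z|-|w|^2-\re(\bar wz)\le\tfrac12|z|^2 .
\]
Since $\re(\bar wz)$ has mean zero, its norm is not decreased by adding a constant. Hence
\[
\|\re(\bar wz)\|\le|w|\,\big\||v_L|-\sqrt R\big\|+\tfrac12\|z\|_{L^4(Y)}^2\le C\sqrt\eps+\tfrac14|w|\,\|z\| .
\]
Inserting this in \eqref{virial} gives
\[
\D_1H\le-\tfrac14R_0\|z\|^2+C\eps .
\]
If $\eps>\eps_0$, the same inequality holds with a larger $C$, because all terms in \eqref{virial} are bounded. Now integrate along rays and over $\xi\in I$.
\end{proof}

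Thus $\delta\coloneqq\eps+\|z\|^2$ is bounded and negligible, and for $|x'-x|\le L$,
\begin{equation}\label{vw}
\|v(x')-w(x)\|+\big||w|-\sqrt R\big|\le C\sqrt\delta .
\end{equation}

\subsection{The phase}
We compare the argument of $w$ with the real function
\[
\psi\coloneqq\frac{J_L-VM_L}R .
\]

\begin{lemma}\label{lemphase}
We have $\im(\bar w\,\D_1w)=R\,\D_1\psi+O(\delta)$. Both $\D_1w$ and $\D_1\psi$ are $O(\sqrt\delta)$.
\end{lemma}
\begin{proof}
Smooth functions of $\xi$ vary by $O(1/t)=O(\sqrt\delta)$ on $[x-L,x+L]$. Freezing such a coefficient in a term of size $\sqrt\delta$ therefore costs $O(\delta)$. Since $q_L=O(\delta)$, \eqref{MJ} gives
\[
\D_1M_L=-2p_L+\lambda_1m_L,\qquad\D_1J_L=-\lambda_2p_L+\tfrac12\lambda_1\lambda_2m_L+\tfrac12\partial_x^2\av\rho_L+O(\delta).
\]
Using $\lambda_{1,2}=2V\mp c$ and $c^2=2Rf'(R)$, we obtain
\begin{equation}\label{psi}
R\,\D_1\psi=-c\,(p-Vm)_L-Rf'(R)m_L+\tfrac12\partial_x^2\av\rho_L+O(\delta).
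\end{equation}

Next, at every point $(x',y)$ with $|x'-x|\le L$,
\[
|\mathcal N-f'(R)(\rho-R)w(x)|\le C\big(e+|v-w(x)|^2\big).
\]
For $\rho\le2R$ this follows from Taylor's formula and Lemma \ref{lemF}(c). For $\rho\ge2R$ both terms on the left are $O(e)$. Averaging \eqref{veq} and using \eqref{vw} now gives
\[
\D_1w=-c\,w_x-V_xw+iw_{xx}-if'(R)m_Lw+O(\delta).
\]
This is $O(\sqrt\delta)$. Since $|w|^2=R+O(\sqrt\delta)$, it follows that
\begin{equation}\label{arg}
\im(\bar w\,\D_1w)=-c\im(\bar ww_x)-Rf'(R)m_L+\re(\bar ww_{xx})+O(\delta).
\end{equation}

Finally,
\[
(p-Vm)_L=\eta_L*\av{\im(\bar vv_x)},\qquad\tfrac12\partial_x^2\av\rho_L=\eta_L'*\av{\re(\bar vv_x)} .
\]
By \eqref{vw}, replacing $\bar v$ by $\bar w(x)$ in these integrals costs $O(\delta)$, and turns them into $\im(\bar ww_x)$ and $\re(\bar ww_{xx})$. So \eqref{psi} and \eqref{arg} agree up to $O(\delta)$.
\end{proof}

\subsection{End of the proof}
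Let $\Gamma\colon\C\to\C$ be smooth, with $\Gamma(w)=w/|w|$ for $|w|\ge\frac14\sqrt{R_0}$, and put $Z=\Gamma(w)\e^{-i\psi}$. Where $|w|\ge\frac12\sqrt{R_0}$, Lemma \ref{lemphase} and \eqref{vw} give
\[
|\D_1Z|=\big||w|^{-2}\im(\bar w\,\D_1w)-\D_1\psi\big|\le C\delta .
\]
Elsewhere $\delta$ is bounded below by \eqref{vw} and $\D_1Z$ is bounded, so again $|\D_1Z|\le C\delta$. Since $\delta$ is negligible, $Z(\xi t,t)$ converges in $L^1(I)$ as $t\to\infty$.

The bounds on $q(t)(\R)$ and $\E(t)$ give $\int_I\delta(\xi t,t)\,\dx\xi\le C/t$. Hence, by \eqref{vw},
\[
\big\|v-\sqrt R\,Z\,\e^{i\psi}\big\|_{L^2(I\times Y)}+\big\||Z|-1\big\|_{L^2(I)}\le Ct^{-1/2},
\]
with all functions evaluated at $x=\xi t$. This holds for a.e.\ large $t$, and so for all large $t$ by continuity. By \eqref{Wlim} and the comparison of mollifiers after Proposition \ref{propW}, we have in $L^1(I)$
\[
\psi=\frac{W_1+W_2}{2R}+o(1)=\frac{W_1^\infty+W_2^\infty}{2R}+\frac b{2R}\,h(bt)+o(1).
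\]
For uniformly bounded functions, convergence in $L^1(I)$ implies convergence in $L^2(I)$. Therefore $R^{-1/2}v\exp(-i\frac b{2R}h(bt))$ converges in $L^2(I\times Y)$ to a function $\e^{i\Theta(\xi)}$.

Since $h$ does not depend on $I$, this defines $\Theta$ on $(\xi_1,\xi_2)$ and proves \eqref{main2} on each $I\times Y$. On the complement $I^c=(\xi_1,\xi_2)\setminus I$, \eqref{coercive} gives
\[
\int_{I^c}\big(\av\rho(\xi t,t)+R\big)\,\dx\xi\le C\big(|I^c|+t^{-1}\big).
\]
Letting $I$ exhaust $(\xi_1,\xi_2)$ proves (a).\hfill$\square$

\section{Proof of Theorem \ref{thm3}}\label{sec3}
\noindent
By \eqref{main1} and \eqref{coercive}, $u$ is bounded in $H^1$ and $u_t$ is bounded in $H^{-1}$ on unit intervals, uniformly in space and time. Hence $u$ is bounded and uniformly continuous on $\R\times[0,\infty)$. For an interval $K\ni0$, put
\[
\omega_K(\xi,t)=\sup_{x\in K}\big|u(\xi t+x,t)-\e^{iV(\xi)x}u(\xi t,t)\big|+\Big|\sqrt{F(|u(\xi t,t)|^2)}-\sqrt{F(R(\xi))}\Big| .
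\]
The functions $V$ and $\sqrt{F(R)}$ are Lipschitz, and $s\mapsto\sqrt{F(s^2)}$ is locally Lipschitz. So the Cauchy--Schwarz inequality and Lemma \ref{lemF}(b) give
\begin{equation}\label{omega}
\omega_K(\xi,t)^2\le C_{|K|}\Big(\int_{\xi t+K}e\,\dx x+t^{-2}\Big).
\end{equation}

Let $E(t)=\int_{t\X}e\,\dx x$. By \eqref{main1} there is a positive function $n(t)\to\infty$ with $\int_1^\infty nE\,\dx t/t<\infty$. Put $\mathcal T=\{t\ge1:n(t)E(t)>1\}$. For large $t$, every point of $t\X$ lies in a unit interval contained in $t\X$. Thus (a) follows from \eqref{omega}.

By \eqref{omega}, \eqref{main1}, and Fubini's theorem, for a.e.\ $\xi\in\X$ the function $\omega_K(\xi,\cdot)$ belongs to $L^2(1,\infty)$ for all $K=[-k,k]$, $k\in\mathbb N$. It is also uniformly continuous, so it tends to zero. This proves (b).\hfill$\square$

\section{Proof of Theorem \ref{thm4}}\label{sec4}
\noindent
Let $\varphi\in C_c^\infty(I_0)$. If $\alpha_+=0$, choose $V_+$ so large that the support of $\varphi$ lies in $(\xi_2,\xi_3)$. On this support $m=\av\rho$ and $\lambda_1=\lambda_2=\xi$. Put $a(t)=\int\varphi(\xi)m\,\dx x$. Two applications of \eqref{system} give
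\[
ta'=\int\varphi'(\xi)(2p-\xi m)\,\dx x,\qquad(ta)''=\frac2t\int\varphi''(\xi)\,\dx q(t)-\frac1{t^3}\int\varphi''''(\xi)\,m\,\dx x .
\]
In the second identity, the first term is integrable on $(1,\infty)$ by \eqref{qint}, and the second is $O(t^{-2})$ by \eqref{coercive}. Hence $(ta)'$ has a finite limit, and $a$ has the same limit. Since $m\ge0$, the limits define a Radon measure $\nu$, and the convergence extends to $\varphi\in C_c(I_0)$.

Let $\alpha_+=0$. Theorem \ref{thm1} with $V_+=\xi_2/2$ gives
\[
\int_{x>\xi_2t}\av{|u_x-\tfrac i2\xi_2u|^2}\,\dx x\le C_0\qquad\text{for all }t .
\]
With any larger $V_+$, it gives a sequence of times tending to infinity along which
\[
\int_{\xi_2t}^{2V_+t}\av{|u_x-\tfrac i2\xi u|^2}\,\dx x\to0 .
\]
By the triangle inequality, $\int_{(\xi_2,2V_+)}(\xi-\xi_2)^2\,\dx\nu\le4C_0$. Letting $V_+\to\infty$ completes the proof.\hfill$\square$

\begin{thebibliography}{99}
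\bibitem{CC} G.-Q. Chen and J. Chen, Stability of rarefaction waves and vacuum states for the multidimensional Euler equations, {\it J. Hyperbolic Differ. Equ.} {\bf 4}, 105--122 (2007).
\bibitem{Da} C.M. Dafermos, The second law of thermodynamics and stability, {\it Arch. Ration. Mech. Anal.} {\bf 70}, 167--179 (1979).
\bibitem{DZ} P. Deift and X. Zhou, Perturbation theory for infinite-dimensional integrable systems on the line. A case study, {\it Acta Math.} {\bf 188}, 163--262 (2002).
\bibitem{Di} R.J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, {\it Indiana Univ. Math. J.} {\bf 28}, 137--188 (1979).
\bibitem{EGGK} G.A. El, V.V. Geogjaev, A.V. Gurevich, and A.L. Krylov, Decay of an initial discontinuity in the defocusing NLS hydrodynamics, {\it Physica D} {\bf 87}, 186--192 (1995).
\bibitem{EH} G.A. El and M.A. Hoefer, Dispersive shock waves and modulation theory, {\it Physica D} {\bf 333}, 11--65 (2016).
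\bibitem{FWZ} E. Fan, Z. Wang, and Y. Zhang, Painlev\'e XXXIV and collisionless shock in the defocusing NLS equation with step-like initial data in the transition regions, arXiv:2606.26911.
\bibitem{FK} E. Feireisl and O. Kreml, Uniqueness of rarefaction waves in multidimensional compressible Euler system, arXiv:1402.2526.
\bibitem{FLQ} S. Fromm, J. Lenells, and R. Quirchmayr, The defocusing nonlinear Schr\"odinger equation with step-like oscillatory initial data, arXiv:2104.03714.
\bibitem{GLT} J. Giesselmann, C. Lattanzio, and A.E. Tzavaras, Relative energy for the Korteweg theory and related Hamiltonian flows in gas dynamics, arXiv:1510.00801.
\bibitem{G} J. Goodman, Nonlinear asymptotic stability of viscous shock profiles for conservation laws, {\it Arch. Ration. Mech. Anal.} {\bf 95}, 325--344 (1986).
\bibitem{H} M.A. Hoefer, Shock waves in dispersive Eulerian fluids, arXiv:1303.2541.
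\bibitem{HI} M.A. Hoefer and B. Ilan, Dark solitons, dispersive shock waves, and transverse instabilities, {\it Multiscale Model. Simul.} {\bf 10}, 306--341 (2012).
\bibitem{J} R. Jenkins, Regularization of a sharp shock by the defocusing nonlinear Schr\"odinger equation, {\it Nonlinearity} {\bf 28}, 2131--2180 (2015).
\bibitem{K} T. Kato, On nonlinear Schr\"odinger equations, {\it Ann. Inst. H. Poincar\'e Phys. Th\'eor.} {\bf 46}, 113--129 (1987).
\bibitem{LZ} F. Lin and P. Zhang, Semiclassical limit of the Gross--Pitaevskii equation in an exterior domain, {\it Arch. Ration. Mech. Anal.} {\bf 179}, 79--107 (2006).
\bibitem{MN} A. Matsumura and K. Nishihara, Asymptotics toward the rarefaction waves of the solutions of a one-dimensional model system for compressible viscous gas, {\it Japan J. Appl. Math.} {\bf 3}, 1--13 (1986).
\bibitem{WY} D.-S. Wang and P. Yan, Rigorous asymptotic analysis for the Riemann problem of the defocusing nonlinear Schr\"odinger hydrodynamics, arXiv:2305.12968.
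\end{thebibliography}
\end{document}
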